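\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ba}{\bar a}
\newcommand{\bb}{\bar b}
\newcommand{\grid}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title{Semistrict Tamsamani $n$-categories and the weak unit conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Paoli showed that a connected Tamsamani $n$-groupoid is equivalent to one which is strict in the first simplicial direction. We show that every Tamsamani $n$-category is naturally equivalent to one which is strict in any one prescribed direction, and that no two of the $n-1$ weak directions can in general be made strict together. We also determine when all directions can be made strict by weakening the units: Kock's fair $n$-groupoids realize all $n$-types if and only if $n\le 4$. For $n\geq 5$ they miss the $n$-type of $S^3\vee S^3$, so the Kock--Simpson conjecture is false.
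\end{abstract}

\maketitle

\section{Introduction}

Weak higher categories cannot in general be replaced by strict ones. Strict $2$-groupoids model $2$-types \cite{MS}, but no strict $3$-groupoid has the $3$-type of $S^2$ \cite{S2}. The semistrictification problem asks how much of the structure can nevertheless be made strict.

In Tamsamani's model \cite{Ta} an $n$-category has $n$ simplicial directions, and composition is weak in the first $n-1$ of them. The main theorem of Paoli \cite{P1} links every $n$-groupoid with connected classifying space, by a zig-zag of $n$-equivalences, to a one-object $n$-groupoid which is strict in direction $1$. For connected $3$-groupoids, direction $2$ can be used instead \cite{P2}. The connectedness and groupoid hypotheses were later removed in \cite{BP} and \cite{P3} for a different target, the weakly globular $n$-fold categories, whose cells no longer form sets. Strictification of direction $1$ is also closely related to the rectification of Segal categories \cite{Be} and of enriched $\infty$-categories \cite{Hau}.

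Our first result (Theorems \ref{one} and \ref{two}) answers the question completely inside Tamsamani's model.

\medskip
\emph{Let $I\subset\{1,\dots,n-1\}$. Every Tamsamani $n$-category is equivalent to one which is strict in all directions in $I$ if and only if $I$ has at most one element. In that case the replacement is functorial and gives an equivalence of homotopy theories.}
\medskip

To go further one must give up something else. Simpson \cite{S2} conjectured that all compositions can be made strict if the units are weakened. Kock \cite{K1} made this precise by means of fair $n$-categories. The resulting \emph{Kock--Simpson conjecture} says that fair $n$-groupoids model $n$-types, and Paoli \cite[\S10]{P1} conjectured that they correspond, in the one-object case, to her semistrict $n$-groupoids. Joyal and Kock \cite{JK} treated simply connected $3$-types. Henry \cite{He} proved a ``regular'' form of Simpson's conjecture for $\infty$-groupoids, and Chanavat and Hadzihasanovic \cite{CH} obtained a semistrictification of that kind for $(\infty,n)$-categories. In these two works only ball-shaped diagrams are composed strictly, which excludes the horizontal composite of two $2$-cells. Both leave Kock's form of the conjecture open.

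Our second result (Theorems \ref{five} and \ref{final}) settles it.

\medskip
\emph{Every $n$-type is the realization of a fair $n$-groupoid if and only if $n\le4$. For $n\ge5$ the $n$-type of $S^3\vee S^3$ is not.}
\medskip

The negative half does not depend on the details of Kock's definition: it assumes only strict compositions, with units and inverses up to homotopy. Nor can an equivalence with $n$-types be rescued by changing the realization functor (Corollary \ref{anyR}).

\section{Organization of the paper and overview of the main results}

The paper has two independent parts, and neither uses cat$^n$-groups.

Section \ref{tam} recalls Tamsamani's model. In Section \ref{semi} we strictify direction $1$ by a Boardman--Vogt construction \cite{BV}, in a form close to the necklaces of \cite{DS}. The point is to do this by functors which fix the terminal object. Such functors can be applied levelwise without destroying the globularity condition, and this moves the strictness to any direction. An Eckmann--Hilton argument, in the spirit of \cite{S2}, excludes two directions.

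Section \ref{weak} introduces groupoids with weak units and their realization. In Section \ref{obs} we show that strictness of the first four directions produces an explicit $6$-cycle, which detects cup products of $3$-dimensional classes. These products vanish in $S^3\vee S^3$. In Section \ref{pos} we show that three directions can be made strict for every homotopy type. Truncation then gives fair models of all $4$-types. Section \ref{further} lists some open questions.

\section{Tamsamani's model}\label{tam}

We use the notation of \cite[\S4]{P1}. Thus $\W_1=\mathrm{Cat}$, and $\W_n$ consists of the simplicial objects $\phi$ in $\W_{n-1}$ with $\phi_0$ discrete whose Segal maps are $(n-1)$-equivalences. We write $\phi_p=\coprod\phi(x_0,\dots,x_p)$, where the $x_i$ are objects. The subcategory $\mathcal T_n$ of $n$-groupoids is closed under $n$-equivalences.

We need three facts from \cite{Ta} about the classifying space $B$ on $\mathcal T_n$. It sends $n$-equivalences to weak equivalences. Every $n$-type is weakly equivalent to some $B\phi$. For $j\le n$, each element of $\pi_j(B\phi,x)$ is represented by a $j$-cell whose source and target are degenerate on $x$.

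\begin{definition}
An object $\phi\in\W_n$ is strict in direction $1$ if its Segal maps are isomorphisms. It is strict in direction $k$, for $1<k<n$, if each $\phi(x_0,\dots,x_p)$ is strict in direction $k-1$. These objects form a full subcategory $\W_n^k$.
\end{definition}

Paoli's category $\mathcal H_n$ consists of the one-object groupoids in $\W_n^1$.

An \emph{$m$-precat} is an $m$-fold simplicial set satisfying the globularity condition: once an index is $0$, it is constant in the later indices. The $m$-precats form the category $\M$ of presheaves on a quotient $\Theta$ of $\Delta^m$.

\begin{theorem}[Simpson \cite{S1,S3}]\label{model}
For $m\ge1$, $\M$ has a cofibrantly generated cartesian model structure in which monomorphisms are cofibrations and fibrant objects lie in $\W_m$. A map in $\W_m$ is a weak equivalence if and only if it is an $m$-equivalence.
\end{theorem}

All objects are cofibrant. Hence the gluing lemma holds, and weak equivalences are stable under finite products, coproducts and pushouts along monomorphisms.

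Let $J\in\M$ be the groupoid with two uniquely isomorphic objects $0,1$. It is contractible. The maximum of objects extends to a commutative monoid structure $\vee$ on $J$, with unit $0$ and absorbing element $1$.

\section{Semistrict Tamsamani $n$-categories}\label{semi}

\subsection{The basic construction}
Let $\phi\in\W_{m+1}$. The idea is to compose formally, by concatenating simplices of $\phi$. A label in $J$ at each vertex interpolates between formal composition (label $1$) and composition in $\phi$ (label $0$).

Fix objects $x=(x_0,\dots,x_p)$ and $\theta\in\Theta$. A \emph{chain} over $x$ at $\theta$ consists of:
\begin{itemize}
\item objects $y_0,\dots,y_N$ and a monotone map $\mu:[p]\to[N]$, preserving both end points, with $y_{\mu(i)}=x_i$; the vertices in the image of $\mu$ are \emph{marked};
\item labels $t_0,\dots,t_N\in J(\theta)$ with $t_0=t_N=1$; the vertices labelled $1$ cut $[N]$ into \emph{blocks};
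\item for each block $[i,j]$, a simplex in $\phi(y_i,\dots,y_j)(\theta)$.
\end{itemize}
Morphisms of $\Theta$ act on labels and simplices. Here and below, whenever a label becomes $1$ we cut its block there and restrict the simplex to the two pieces. There are two \emph{reductions}.
\begin{itemize}
\item[(R1)] Delete an unmarked vertex labelled $0$, applying the face operator in its block.
\item[(R2)] Collapse an edge $(i-1,i)$ along which the simplex of its block is degenerate. The new vertex has label $t_{i-1}\vee t_i$ and inherits the marks of both vertices.
\end{itemize}
Reductions are compatible with the action of $\Theta$, so chains modulo reductions form an object $\Psi(x)$ of $\M$.

Each class contains exactly one irreducible chain. Indeed, reductions decrease $N$, so it suffices to compare two reductions of one chain. If (R1) deletes an end of the edge collapsed by (R2), the results agree because $d_is_i=d_{i+1}s_i=\id$ and $t\vee0=t$. In all other cases the two reductions commute, by the simplicial identities and the associativity of $\vee$.

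An operator $\alpha:[q]\to[p]$ acts by keeping the part of a chain between $\mu\alpha(0)$ and $\mu\alpha(q)$, with end labels $1$ and marking $\mu\alpha$. It takes a reduction to a reduction or an equality. So $\Psi$ is a simplicial object in $\M$ with $\Psi_0=\phi_0$. Taking $\mu=\id$ and all inner labels $0$ defines $\iota:\phi\to\Psi$. This map is simplicial by (R1) and (R2), and injective by the Eilenberg--Zilber lemma.

\begin{lemma}\label{iota}
Each map $\iota:\phi(x)\to\Psi(x)$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $K$ be the presheaf of chains with given $(y,\mu)$, and let $D\subset K$ consist of the chains to which (R2) applies. Define $Z\subset K$ as follows. If $\mu$ is surjective, require all inner labels to be $0$. Otherwise require some unmarked vertex to have label $0$.

By uniqueness of irreducible representatives, $\Psi(x)$ is obtained from $\phi(x)$ by successive pushouts of the inclusions $Z\cup D\subset K$. One takes first the surjective $\mu$, by increasing $N$, and then the others, by increasing $N$. It remains to show that these inclusions are weak equivalences.

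For a set $E$ of edges and a set $I$ of inner vertices, let $K_E^I\subset K$ consist of the chains which are degenerate along $E$ and have label $0$ on $I$. Suppose it is nonempty. If $I$ contains all inner vertices, then $K^I_E=\phi(y/E)$, where $y/E$ is the string with $E$ collapsed.

We claim that $\phi(y/E)\to K_E^I$ is always a weak equivalence, and use induction on the number of inner vertices outside $I$. Let $i$ be such a vertex. Then $K_E^I$ is the mapping cylinder, formed with $J$, of the map
\[
K_E^{I\cup\{i\}}\longrightarrow \{c\in K_E^I: t_i=1\}
\]
which cuts at $i$. The target is a product of two presheaves of the same kind. By induction and the Segal condition this map is a weak equivalence, and the claim follows.

Put $K_E=K_E^\emptyset$. The object $Z\cap K_E$ is the union of a nonempty finite family of the $K_E^I$, and their intersections have the same form. By the claim and the gluing lemma, $Z\cap K_E\to K_E$ is a weak equivalence for every $E$. In particular so is $Z\to K$.

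Next, $D$ is the union of the $K_{\{e\}}$, whose intersections are the $K_E$. So $Z\cap D\to D$ is a weak equivalence, and hence so is $Z\to Z\cup D$. The result follows by 2-out-of-3.
\end{proof}

Concatenation of chains, with label $1$ at the junction, makes the $\Psi(x_0,x_1)$ into a category $C\phi$ enriched in $\M$. We identify enriched categories with their nerves. Concatenating and marking the junctions gives a simplicial map $j:C\phi\to\Psi$, which is a section of the Segal maps of $\Psi$. These are weak equivalences by Lemma \ref{iota}. Thus $j$ is levelwise a monomorphism and a weak equivalence.

If $\phi$ is terminal then every edge is degenerate, so $\Psi=C\phi=\phi$. The same equalities hold if $\phi$ is empty.

\subsection{Semistrictification result}

\begin{theorem}\label{one}
Let $1\le k<n$. There are functors $S_k:\W_n\to\W_n^k$ and $Q_k:\W_n\to\W_n$ and natural $n$-equivalences
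\[
\phi\longrightarrow Q_k\phi\longleftarrow S_k\phi
\]
which are the identity on objects. The inclusion $\W_n^k\subset\W_n$ induces an equivalence of the localizations at the $n$-equivalences, both ordinary and simplicial. The same holds for $n$-groupoids.
\end{theorem}

\begin{proof}
Let $k=1$ and $m=n-1$. We need two fibrant replacements which fix the terminal and the empty object. We may assume that the generating trivial cofibrations $A\to A'$ of $\M$ have nonempty domain.

Run the small object argument on $X\in\M$, but attach no cell for a map $A\to X$ which factors through the point. Such a map already has a constant extension. The construction is functorial: if the attaching map of a cell becomes constant, send the cell to that constant extension. We obtain a fibrant replacement $R$ which fixes $*$ and $\emptyset$.

Do the same for an $\M$-category $\mathcal C$, freely attaching $A'$ along all maps $A\to\mathcal C(x,y)$ which are not constant at an identity. This gives a natural functor $\mathcal C\to R'\mathcal C$, which is the identity on objects and whose target has fibrant hom-objects. Again $R'$ fixes $*$ and $\emptyset$. The monoid axiom holds in $\M$ since all objects are cofibrant. Hence such attachments are weak equivalences on hom-objects \cite[\S6]{SS}.

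Now put
\[
S_1\phi=R'C\phi,\qquad (Q_1\phi)(x)=R\big(\Psi(x)\amalg_{(C\phi)(x)}(S_1\phi)(x)\big).
\]
The maps $\phi(x)\to(Q_1\phi)(x)\leftarrow(S_1\phi)(x)$ are weak equivalences between objects of $\W_m$. So $Q_1\phi\in\W_n$, $S_1\phi\in\W_n^1$, and we have the required $n$-equivalences.

If $\phi\in\W_n^1$, composing the edges of a chain gives an enriched functor $C\phi\to\phi$. On hom-objects it is a retraction of $\iota$. We therefore also have natural equivalences
\begin{equation}\label{inside}
S_1\phi\longrightarrow R'\phi\longleftarrow\phi\qquad\text{inside }\W_n^1 .
\end{equation}

For $k>1$ define $(S_k\phi)(x)=S_{k-1}(\phi(x))$, and treat $Q_k$ and $R'$ likewise. By induction these functors fix $*$ and $\emptyset$, so level $0$ is unchanged and remains discrete. The new objects are levelwise equivalent to $\phi$, and hence satisfy the Segal condition. This gives the required equivalences, together with the analogue of \eqref{inside} inside $\W_n^k$.

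Thus $S_k$ is inverse to the inclusion up to zig-zags of natural equivalences, which proves the statement on localizations. All the functors preserve $\mathcal T_n$.
\end{proof}

If $\phi$ is a connected groupoid, applying $S_1$ to the full subgroupoid on one object gives an equivalent object of $\mathcal H_n$. This recovers the main theorem of \cite{P1}.

\begin{theorem}\label{two}
Let $1\le i<j<n$. A Tamsamani $n$-groupoid representing the $n$-type of $S^j$ is not equivalent to any object of $\W_n^i\cap\W_n^j$.
\end{theorem}

\begin{proof}
Let $\phi$ be a groupoid in $\W_n^i\cap\W_n^j$ and let $x$ be an object. Consider the elements of $\phi$ of degree $(1,\dots,1,p,1,\dots,1,q,0,\dots,0)$, with $p$ in place $i$ and $q$ in place $j$. Let $Y_{p,q}$ consist of those whose vertices in direction $j$ are all degenerate on $x$. By globularity the same then holds in each earlier direction. So $Y_{0,q}=Y_{p,0}=*$, and there is a map $S^{j-2}\wedge|Y|\to B\phi$.

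The Segal maps of the bisimplicial set $Y$ are bijective in both directions. By the Eckmann--Hilton argument, $Y$ is the double nerve of a commutative monoid, so $|Y|$ is a commutative topological monoid. Hence every pointed map $S^2\to|Y|$ extends to the infinite symmetric product $\mathbb{CP}^\infty$, and so kills the Hopf map $\eta$.

Every element of $\pi_j(B\phi,x)$ is represented in $Y_{1,1}$, and therefore factors through the $(j-2)$-fold suspension of such a map. Its composite with $\Sigma^{j-2}\eta$ is thus zero. This fails for the generator of $\pi_j$ of the $n$-type of $S^j$, since $j+1\le n$.
\end{proof}

\section{Groupoids with weak units}\label{weak}

In this section we isolate the properties of fair $n$-groupoids which we shall use.

\subsection{Semi-$n$-groupoids}
A \emph{semi-$0$-category} is a set. A \emph{semi-$n$-category} $G$ is a category without identities enriched in semi-$(n-1)$-categories. Thus two $k$-cells can be composed in each direction $i\le k$, along a common $(i-1)$-cell. The associativity and interchange laws hold strictly.

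The nerve $NG$ is an $n$-fold semi-simplicial set. If $p_1,\dots,p_k>0$, and either $k=n$ or $p_{k+1}=0$, its elements of degree $(p_1,\dots,p_n)$ are the composable $p_1\times\dots\times p_k$ arrays of $k$-cells.

The \emph{realization} of a set is the set itself. For $n\geq1$, $|G|$ is the realization $\|B_\bullet\|$ of the semi-simplicial space
\[
B_0=\mathrm{Ob}\,G,\qquad B_p=\coprod|G(x_0,x_1)\times\dots\times G(x_{p-1},x_p)|.
\]
Collapsing the constant directions gives a weak equivalence $\|NG\|\to|G|$. For a strict $n$-category, $|G|$ is equivalent to the usual classifying space.

\begin{definition}\label{sg}
Every set is a semi-$0$-groupoid. A semi-$n$-category $G$ is a semi-$n$-groupoid if
\begin{itemize}
\item[(i)] each $G(x,y)$ is a semi-$(n-1)$-groupoid;
\item[(ii)] the sets $\pi_0|G(x,y)|$ form a groupoid under composition;
\item[(iii)] composition with any point of $|G(x,y)|$ gives weak equivalences $|G(y,z)|\to|G(x,z)|$ and $|G(w,x)|\to|G(w,y)|$.
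\end{itemize}
\end{definition}

Conditions (ii) and (iii) make sense by part (b) of the next lemma in dimension $n-1$. The lemma is a standard delooping argument; compare \cite{Har,ER}.

\begin{lemma}\label{loop}
Let $G$ and $G'$ be semi-$n$-groupoids.
\begin{itemize}
\item[(a)] If $n\ge1$, the canonical map from $|G(x,y)|$ to the space of paths from $x$ to $y$ in $|G|$ is a weak equivalence.
\item[(b)] $G\times G'$ is a semi-$n$-groupoid, and $|G\times G'|\to|G|\times|G'|$ is a weak equivalence.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Put
\[
D_p=\coprod_{x_0,\dots,x_p}|G(x_0,x_1)\times\dots\times G(x_p,y)|\subset B_{p+1}.
\]
By (iii), the projection $D_\bullet\to B_\bullet$ forms homotopy cartesian squares with all face maps. By Segal's lemma \cite[\S2]{ER}, the homotopy fibre of $\|D_\bullet\|\to|G|$ over $x$ is then $|G(x,y)|$. The inclusions $D_p\subset B_{p+1}$ give a homotopy from this projection to the constant map at $y$. On the fibre this homotopy is the canonical map. So for (a) it suffices to show that $\|D_\bullet\|$ is contractible.

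Let $D'_p\subset D_{p+1}$ be the part with $x_{p+1}=y$, so that $\|D'_\bullet\|\simeq\|D_\bullet\|\times|G(y,y)|$. Composing the last two factors gives a map $\|D'_\bullet\|\to\|D_\bullet\|$. The inclusions $D'_p\subset D_{p+1}$ give a homotopy from it to the projection onto $|G(y,y)|\subset D_0$. Restrict to a point of $|G(y,y)|$, which exists by (ii). We get a null-homotopic self-map of $\|D_\bullet\|$ which is a weak equivalence by (iii). This proves (a).

The conditions for $G\times G'$ follow by induction. The map in (b) is bijective on components by (ii). It is a weak equivalence on path spaces by (a) and induction.
\end{proof}

If $u,v$ are parallel $3$-cells, then $v-u$ is a $3$-cycle of $NG$.

\begin{lemma}\label{hur}
Let $G$ be a semi-$n$-category, $n\ge4$.
\begin{itemize}
\item[(a)] The class $[v-u]\in H_3(|G|;\Z)$ is unchanged when $u$ and $v$ are composed with the same $3$-cell, on the same side and in any direction.
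\item[(b)] Suppose that $G$ is a semi-$n$-groupoid and $|G|$ is $2$-connected. Given $u$, every element of $H_3(|G|;\Z)$ has the form $[v-u]$. If $[v-u]=0$, there is a $4$-cell $u\to v$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), take the boundary of the difference of the two composable pairs.

For (b), let $u:\rho\to\rho'$. Three applications of Lemma \ref{loop}(a) identify $|G(\rho,\rho')|$ with the space of maps $[0,1]^3\to|G|$ having the same boundary as the cube $u$. Taking the difference with $u$ is thus a bijection from $\pi_0|G(\rho,\rho')|$ to $\pi_3|G|\cong H_3(|G|;\Z)$, and it sends $v$ to $[v-u]$. By (ii), two $3$-cells in one component are joined by a $4$-cell.
\end{proof}

\subsection{Fair $n$-groupoids}
We use the description of fair categories by objects, arrows and units \cite{K1}; see also \cite[\S5]{P4}. A fair $0$-category is a set. A fair $n$-category is a category without identities $G$ enriched in fair $(n-1)$-categories, together with semigroups $U(x)$ in fair $(n-1)$-categories and homomorphisms $U(x)\to G(x,x)$. The maps
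\[
U(x)\to *,\qquad U(x)\times G(x,y)\to G(x,y)\leftarrow G(x,y)\times U(y)
\]
are required to be equivalences. Morphisms preserve all this structure.

Equivalences and groupoids are defined as in Tamsamani's model. An equivalence is essentially surjective and an equivalence on hom-objects. In a fair $n$-groupoid the hom-objects are fair $(n-1)$-groupoids and all arrows are invertible up to equivalence. Strict $n$-categories are fair, with $U(x)=*$.

Forgetting the units at every level gives a semi-$n$-category, and we write $|G|$ for its realization.

\begin{lemma}\label{fair}
A fair $n$-groupoid is a semi-$n$-groupoid. A morphism of fair $n$-groupoids is an equivalence if and only if its realization is a weak equivalence.

Conversely, let $G$ and $U(x)\to G(x,x)$ be data as above, with all $G(x,y)$ and $U(x)$ fair $(n-1)$-groupoids. If $G$ is a semi-$n$-groupoid and each $|U(x)|$ is contractible, then these data form a fair $n$-groupoid.
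\end{lemma}

\begin{proof}
We use induction on $n$. Conditions (i) and (ii) are the groupoid condition. The space $|U(x)|$ is contractible and its points act by weak equivalences. Every arrow has an inverse up to homotopy, so (iii) holds. The statement on morphisms follows from Lemma \ref{loop}(a). The converse follows from (ii), (iii) and the statement on morphisms in dimension $n-1$.
\end{proof}

\section{An obstruction in dimension five}\label{obs}

The idea is as follows. Place two cells $a,b$ on the left factor of a horizontal composite, and move them to the right factor in reversed order. The two moves cross, so no interchange law says that they commute. This configuration is due to Forest and Mimram \cite{FM}. With one more direction available, the moves can be made to commute by sliding $a$ either above or below $b$, much as in \cite{K2}. In a space these two homotopies differ by a Whitehead product. With strict compositions both are equalities. We turn this into a homology computation, with coefficients in $\F$.

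Composition is written in diagrammatic order. We use $\otimes$ for direction $1$ and juxtaposition for direction $2$, with juxtaposition binding more tightly.

\subsection{Crossings}
Let $H$ be a semi-$3$-category, with third composition written ``$;$''. A \emph{crossing} $D$ in $H$ consists of:
\begin{itemize}
\item a $1$-cell $f:x\to x$ and $2$-cells $p,a,\ba,b,\bb:f\to f$;
\item a $3$-cell $e_z:z\to z$ for each of these five symbols $z$;
\item $3$-cells $A:a\otimes\ba\to\ba\otimes a$ and $B:b\otimes\bb\to\bb\otimes b$.
\end{itemize}
To \emph{erase $a$} is to replace $(a,e_a,A)$ by $(\ba,e_{\ba},e_{\ba}\otimes e_{\ba})$, and similarly for $b$. This gives four crossings, including $D$.

For an expression $c$ in the data, let $\Sigma c$ be the sum of its values on the four crossings. Then $\Sigma c=0$ unless $c$ \emph{involves both letters}, that is, contains one of $a,e_a,A$ and one of $b,e_b,B$.

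Put $e=e_p$, $A_-=(e_a\otimes e_{\ba});A$ and $A_+=A;(e_{\ba}\otimes e_a)$, and define $B_\pm$ likewise. Consider the following pairs of $3$-cells, composable in direction $2$:
\begin{align*}
c_1&=\big[(e\otimes e\,e_{\bb})A_-\ \big|\ e_b\,e\otimes e\big],&
c_2&=\big[(e\,e_{\ba}\otimes e)B_+\ \big|\ e\otimes e_a\,e\big],\\
c_3&=\big[e\,e_a\otimes e\ \big|\ B_-(e\otimes e_{\ba}\,e)\big],&
c_4&=\big[e\otimes e\,e_b\ \big|\ A_+(e_{\bb}\,e\otimes e)\big].
\end{align*}
They have degree $(1,2,1)$ in $NH$. Let $m_k$ be the composite of $c_k$.

The source and target of $c_k$ are obtained by tensoring the two rows of the following arrays $g_k^-$ and $g_k^+$, of degree $(2,2,0)$:
\begin{align*}
g_1^-&=\grid{pa}{bp}{p\bb\ba}{p},& g_1^+&=\grid{p\ba}{bp}{p\bb a}{p},\\
g_2^-&=\grid{p\ba b}{p}{p\bb}{ap},& g_2^+&=\grid{p\ba\bb}{p}{pb}{ap},\\
g_3^-&=\grid{pa}{bp}{p}{\bb\ba p},& g_3^+&=\grid{pa}{\bb p}{p}{b\ba p},\\
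g_4^-&=\grid{p}{a\bb p}{pb}{\ba p},& g_4^+&=\grid{p}{\ba\bb p}{pb}{ap}.
\end{align*}
In particular $(m_1,m_2)$ and $(m_3,m_4)$ are composable pairs, of degree $(1,1,2)$. Define the $4$-chain
\[
Y(D)=\Sigma\Big((m_1,m_2)+(m_3,m_4)+\sum_{k=1}^4(c_k+g_k^-+g_k^+)\Big).
\]

\begin{lemma}\label{cross}
We have $\partial Y(D)=\Sigma\big((m_1;m_2)+(m_3;m_4)\big)$. If $D$ is unchanged by erasing $a$, or by erasing $b$, then $m_1;m_2=m_3;m_4$ and $Y(D)=0$.
\end{lemma}

\begin{proof}
Only faces involving both letters count. For $(m_1,m_2)$ these are $m_1$, $m_2$ and $m_1;m_2$, and similarly for $(m_3,m_4)$. For $c_k$ they are $m_k$ and the source and target of $c_k$. The last two cancel against the faces of $g_k^\pm$ obtained by tensoring the rows.

Consider the other faces of the $g_k^\pm$. No column involves both letters. The rows which do are the top rows of $g_1^-,g_3^-$, which are equal, and the bottom rows of $g_2^+,g_4^+$, which are equal. The faces obtained by composing the two columns agree in the pairs $(g_1^-,g_3^-)$, $(g_1^+,g_2^-)$, $(g_3^+,g_4^-)$ and $(g_2^+,g_4^+)$. This proves the formula.

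Suppose that $D$ is unchanged by erasing $b$. Then the terms of $Y(D)$ cancel in pairs. Put $u=e_{\bb}$ and take powers with respect to ``$;$''. We have $B_\pm=u^2\otimes u^2$, so the interchange law gives
\[
m_2=(e\otimes e\,u^2)(e_{\ba}\otimes e_a)(u^2e\otimes e),\qquad
m_3=(e\otimes e\,u^2)(e_a\otimes e_{\ba})(u^2e\otimes e).
\]
Hence $m_1;m_2$ and $m_3;m_4$ both equal
\[
(e^2\otimes e^2u^3)\big((e_a\otimes e_{\ba});A;(e_{\ba}\otimes e_a)\big)(u^3e^2\otimes e^2).
\]
If $D$ is unchanged by erasing $a$, put $v=e_{\ba}$. In the same way, both composites equal
\[
(e^2v^3\otimes e^2)\big((e_b\otimes e_{\bb});B;(e_{\bb}\otimes e_b)\big)(e^2\otimes v^3e^2).\qedhere
\]
\end{proof}

\subsection{The $6$-cycle}
Now let $G$ be a semi-$n$-category with $n\ge4$. Write $\circ$ for direction $3$ and ``$;$'' for direction $4$.

\begin{proposition}\label{cycle}
Suppose given cells $f:x\to x$ and $\rho:f\to f$, $3$-cells $\varepsilon,\alpha,\beta:\rho\to\rho$ with endomorphisms $e_\varepsilon,e_\alpha,e_\beta$, and $4$-cells
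\[
\mathsf A:\alpha\otimes\varepsilon\to\varepsilon\otimes\alpha,\qquad
\mathsf B:\beta\otimes\varepsilon\to\varepsilon\otimes\beta .
\]
Then there is a class $[Z]\in H_6(|G|;\F)$ such that, for all $\xi,\zeta\in H^3(|G|;\F)$,
\[
(\xi\smile\zeta)[Z]=\xi[\alpha-\varepsilon]\,\zeta[\beta-\varepsilon]+\xi[\beta-\varepsilon]\,\zeta[\alpha-\varepsilon].
\]
\end{proposition}

\begin{proof}
For $r=1,2$ define a semi-$3$-category $G^{[r]}$ as follows. It has the objects and $1$-cells of $G$. Its $2$-cells are the $\circ$-composable $r$-tuples of $3$-cells of $G$, and its $3$-cells are the $\circ$-composable $r$-tuples of $4$-cells. The compositions are those of directions $1,2,4$, taken componentwise. Thus
\[
(NG^{[r]})_{i,j,k}=(NG)_{i,j,r,k,0,\dots,0},
\]
and the faces in direction $3$ are morphisms $d_0,d_1,d_2:G^{[2]}\to G^{[1]}$.

Put $E=e_\varepsilon\otimes e_\varepsilon$. Define crossings $D^\pm$ in $G^{[2]}$ by $p=(\varepsilon,\varepsilon)$ and
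\[
\begin{array}{c|cccc}
&a&b&A&B\\ \hline
D^+&(\varepsilon\circ\alpha,\ \varepsilon)&(\varepsilon,\ \beta\circ\varepsilon)&(E\circ\mathsf A,\ E)&(E,\ \mathsf B\circ E)\\
D^-&(\varepsilon,\ \alpha\circ\varepsilon)&(\varepsilon\circ\beta,\ \varepsilon)&(E,\ \mathsf A\circ E)&(E\circ\mathsf B,\ E).
\end{array}
\]
The cells $\ba,\bb$ are obtained by replacing $\alpha,\beta$ by $\varepsilon$. The cells $e_z$ are obtained by replacing $\varepsilon,\alpha,\beta$ by $e_\varepsilon,e_\alpha,e_\beta$. Let $Z=Y(D^+)+Y(D^-)$, regarded as a $6$-chain of $NG$.

\emph{$Z$ is a cycle.} Each of the components $d_0D^\pm$ and $d_2D^\pm$ is unchanged by erasing one of the letters. This remains so after further erasures. By Lemma \ref{cross}, the equality $m_1;m_2=m_3;m_4$ holds in each component, hence in $G^{[2]}$, for all the crossings concerned. So the boundary of $Y(D^\pm)$ in directions $1,2,4$ vanishes.

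In direction $3$, the same lemma gives $d_0Y(D^\pm)=d_2Y(D^\pm)=0$. Finally $d_1D^+=d_1D^-$ by associativity of $\circ$, so $d_1Z=0$.

\emph{The cup product.} Represent $\xi,\zeta$ by cocycles on $NG$, and use the Alexander--Whitney formula in each direction. The value of $\xi\smile\zeta$ on an array is then a sum of terms $\xi(\text{front face})\,\zeta(\text{back face})$, with both faces of total degree $3$.

A face of total degree $3$ can be affected by erasure only if it has degree $(1,1,1,0)$, since otherwise it consists of cells of dimension at most $2$. It then comes from a single component of $G^{[2]}$, so it depends on at most one letter. Therefore a term survives $\Sigma$ only if the array has degree $(2,2,2,0)$, its first corner involves one letter, and its last corner involves the other.

Among the $g_k^\pm$, only $g_3^+$ and $g_2^-$ have both letters on the main diagonal. In $g_3^+$ the letter $a$ comes first, and it lies in the first component only for $D^+$. In $g_2^-$ the letter $b$ comes first, and it lies in the first component only for $D^-$.

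In these two cases each corner is a composite of $\alpha$ or $\beta$ with copies of $\varepsilon$. By Lemma \ref{hur}(a), the two contributions are $\xi[\alpha-\varepsilon]\,\zeta[\beta-\varepsilon]$ and $\xi[\beta-\varepsilon]\,\zeta[\alpha-\varepsilon]$.
\end{proof}

\begin{theorem}\label{five}
Let $n\ge5$. The $n$-type of $S^3\vee S^3$ is not the realization of a semi-$n$-groupoid. In particular it is not the realization of a fair $n$-groupoid.
\end{theorem}

\begin{proof}
Let $X$ be this $n$-type, and suppose that $|G|\simeq X$. By Definition \ref{sg}, every cell of dimension less than $n$ has an endomorphism. So we can choose $x,f,\rho,\varepsilon$ as in Proposition \ref{cycle}. By Lemma \ref{hur}(b), choose $\alpha,\beta$ such that $[\alpha-\varepsilon]$ and $[\beta-\varepsilon]$ form a basis of $H_3(X;\Z)$. By Lemma \ref{hur}(a),
\[
[\alpha\otimes\varepsilon-\varepsilon\otimes\varepsilon]=[\alpha-\varepsilon]=[\varepsilon\otimes\alpha-\varepsilon\otimes\varepsilon].
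\]
So $\mathsf A$ exists by Lemma \ref{hur}(b), and likewise $\mathsf B$.

Let $\xi,\zeta$ be the dual basis of $H^3(X;\F)$. Proposition \ref{cycle} gives $\xi\smile\zeta\ne0$. But $X$ is obtained from $S^3\vee S^3$ by attaching cells of dimension at least $n+2\ge7$. Hence $H^6(X;\F)=0$, a contradiction.
\end{proof}

In particular, for $n\geq5$, one-object fair $n$-groupoids represent fewer homotopy types than $\mathcal H_n$ does.

\subsection{Other realization functors}
Let $\mathcal G$ be the category of fair $n$-groupoids, or that of semi-$n$-groupoids. Its equivalences are the maps inducing weak equivalences of $|-|$. By Lemma \ref{loop}, the homotopy groups of $|G|$ are those read off from the cells of $G$.

Following \cite{S2}, a \emph{realization functor} is a functor $R$ from $\mathcal G$ to $n$-types, with a natural map $\mathrm{Ob}\,G\to RG$ and natural isomorphisms $\pi_0|G|\cong\pi_0RG$ and $\pi_i(|G|,x)\cong\pi_i(RG,x)$.

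\begin{corollary}\label{anyR}
Let $n\ge5$ and let $R$ be a realization functor. There is no functor $\Pi$ from $n$-types to $\mathcal G$, preserving equivalences, such that $R\Pi$ and $\Pi R$ are linked to the identities by zig-zags of natural equivalences.
\end{corollary}

\begin{proof}
Suppose that $\Pi$ exists, and put $\Phi X=|\Pi X|$. Then $\Phi(*)$ is contractible. In the $\infty$-category of $n$-types the identity functor is corepresented by the point. The Yoneda lemma therefore gives a natural map $\gamma:X\to\Phi X$.

We have $\pi_0\Phi X\cong\pi_0X$ naturally. The only natural endomorphism of $\pi_0$ is the identity, so $\gamma$ is bijective on components. After choosing an object of $\Pi(*)$, we also have $\pi_i\Phi X\cong\pi_iX$ naturally in pointed simply connected $X$. Naturality for maps out of the $n$-type of $S^i$ shows that $\gamma$ acts on $\pi_i$ as multiplication by an integer $k_i$, independent of $X$, for $2\le i\le n$.

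To compute $k_i$, let $L$ be the usual functor from chain complexes concentrated in degrees $0,\dots,n$ to strict $n$-groupoids. Choose the element of $\pi_0RL\Z$ which maps to $1\in\Z=\pi_0|L\Z|$ under $\gamma$ and the equivalence $\Phi RL\Z\simeq|L\Z|$. By the Yoneda lemma it determines the first map in a natural composite
\[
\nu_C:\Map(\Z,C)\longrightarrow RLC\overset{\gamma}{\longrightarrow}\Phi RLC\simeq|LC|,
\]
where $\Map$ is the derived mapping space. We have $\nu_\Z(1)=1$, so $\nu_\Z$ is an equivalence by naturality.

The source and target of $\nu$ send short exact sequences to fibre sequences. For the target this holds because $NL$ is an exact functor to multi-simplicial abelian groups. Use the sequences $\Z[i-1]\to C_i\to\Z[i]$ with $C_i$ acyclic. By induction, $\nu_{\Z[i]}$ is an equivalence for $i\le n$. Thus $\gamma$ is surjective on $\pi_iRL\Z[i]=\Z$, and $k_i=\pm1$.

It follows that $|\Pi X|\simeq X$ for every simply connected $n$-type $X$. This contradicts Theorem \ref{five}.
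\end{proof}

\section{Fair models of $4$-types}\label{pos}

In this section we model any connected space $X$ by a semi-$3$-category whose $3$-cells form simplicial sets. As in \cite{JK}, the $2$-cells are string diagrams. To each diagram we attach a contractible space, and the $3$-cells are maps between these spaces. Composition in direction $3$ is then composition of maps, and so is strict. The spaces are a two-sided simplicial version of the crossed $G$-sets of \cite{FY}. As in the weakly globular models of \cite{BP}, we start from a d\'ecalage.

\subsection{Admissible objects}
Let $\Lambda$ be a simplicial group with $B\Lambda\simeq X$, and let $\Gamma=\Lambda_0$. Let $P$ be the d\'ecalage of $\Lambda$, so that $P_k=\Lambda_{k+1}$. The omitted face is a surjective homomorphism $P\to\Lambda$, hence a Kan fibration. The group $\Gamma$ embeds in $P$ as a constant subgroup, and $P=\coprod_{g\in\Gamma}P^g$, where $P^g$ is contractible and contains $g$.

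Put $A(g,h)=P^g\times_\Lambda P^h$. This is a model for the space of paths from $g$ to $h$ in $\Lambda$. The contractible group $K=P^1\times P^1$ acts on $P^g$ by $p\mapsto upv^{-1}$, and diagonally on $A(g,h)$.

An \emph{admissible object} over $A(g,h)$ is a contractible simplicial set $Y$ with a free $K$-action and an equivariant Kan fibration $Y\to A(g,h)$. We write $\Map(Y,Y')$ for the simplicial set of equivariant maps over $A(g,h)$.

\begin{lemma}\label{adm}
\begin{itemize}
\item[(a)] Each component of $A(g,h)$ is the image of an admissible object.
\item[(b)] Let $Y,Y'$ be admissible over $A(g,h)$, and let $y\in Y$ be a vertex over $a$. Evaluation at $y$ is a trivial fibration from $\Map(Y,Y')$ to the fibre $Y'_a$. Every vertex of $\Map(Y,Y')$ is invertible up to homotopy.
\item[(c)] If $Y,Y'$ are admissible over $A(g,h)$ and $A(h,k)$, then $Y\times_PY'$ is admissible over $A(g,k)$.
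\item[(d)] If $Y,Y'$ are admissible over $A(g,h)$ and $A(g',h')$, then the quotient $Y\otimes Y'$ of $Y\times Y'$ by $(yu,y')\sim(y,uy')$, $u\in P^1$, is admissible over $A(gg',hh')$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the simplicial model structure on $K$-simplicial sets with the underlying weak equivalences and fibrations. Its cofibrant objects are those with free action.

For (a), factor an orbit map $K\to A(g,h)$ as a trivial cofibration followed by a fibration. For (b), the orbit of $y$ is a trivial cofibration $K\to Y$. Moreover, any map $Y\to Y'$ is a weak equivalence between fibrant and cofibrant objects over $A(g,h)$.

In (c), the fibre product is taken along fibrations over the contractible $P^h$, so it is contractible. The action is free. The map $A(g,h)\times_PA(h,k)\to A(g,k)$ is a base change of $P^h\to\Lambda$, so the structure map is a composite of fibrations.

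In (d) we divide by a free action of a contractible group, so the quotient is contractible. The remaining action is free. Multiplication in the simplicial group $P\times_\Lambda P$ is a fibration, hence so is $Y\times Y'\to A(gg',hh')$. This property descends along the surjective fibration $Y\times Y'\to Y\otimes Y'$.
\end{proof}

\subsection{String diagrams}
A \emph{word} is a nonempty finite sequence in $\Gamma$. We write $P^w$ and $A(w,w')$ for the objects attached to the products of the words. For each pair of words and each component of $A(w,w')$, take a generator $\sigma:w\to w'$ and choose an admissible object $S_\sigma$ with that image.

By \cite{JS}, the morphisms of the free strict monoidal category on these generators are the deformation classes of progressive plane diagrams. A \emph{diagram} will mean such a morphism which is built from generators, without identities, by tensor products $D\otimes D'$ and composites $DD'$. Its wires are coloured by $\Gamma$ and its nodes by generators.

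Every node has an input and an output, so every wire lies on a path from the input boundary to the output boundary. This has two consequences. First, distinct gaps between input wires lie in distinct regions, counting the two outer gaps, and likewise for output wires. Second, a deformation of a diagram to itself fixes all wires, nodes and regions, because it fixes the input wires and the order of the wires at each node. So the sets of wires, nodes and regions of a diagram are well defined.

A \emph{labelling} of $D$, in a given simplicial degree, assigns an element $p_e\in P^g$ to each wire $e$ of colour $g$, and an element $s_v\in S_\sigma$ to each node $v$ of colour $\sigma$. We require $s_v$ to lie over the pair formed by the product of its input labels and the product of its output labels.

A function $u$ from the regions to $P^1$ acts on labellings by
\[
p_e\mapsto u_l\,p_e\,u_r^{-1},\qquad s_v\mapsto u_l\,s_v\,u_r^{-1},
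\]
where $l$ and $r$ are the regions to the left and right of the wire or node. Let $Y_D$ be the simplicial set of labellings modulo the functions which are trivial on the two outer regions. The outer regions give an action of $K$. For $D:w\to w'$, the products of the boundary labels give a map $Y_D\to P^w\times P^{w'}$.

\begin{lemma}\label{glue}
Restriction of labellings gives isomorphisms
\[
Y_\sigma\cong S_\sigma,\qquad Y_{D\otimes D'}\cong Y_D\otimes Y_{D'},\qquad Y_{DD'}\cong Y_D\times_PY_{D'} .
\]
Hence $Y_D$ is admissible over $A(w,w')$ for every $D:w\to w'$.
\end{lemma}

\begin{proof}
Two elements of $P^{g_1}\times\dots\times P^{g_m}$ with the same product differ by a unique function on the $m-1$ inner gaps. This gives the first isomorphism. The second holds because $D\otimes D'$ merges the right region of $D$ with the left region of $D'$.

For the third, take labellings of $D$ and $D'$ with the same product along the common boundary. The inner gaps of this boundary lie in distinct inner regions of $D'$. So we can change the second labelling, within its class, to agree with the first on each common wire. This proves surjectivity.

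Suppose that two labellings of $DD'$ differ by $u$ on $D$ and by $u'$ on $D'$. By the uniqueness above, $u$ and $u'$ agree on the common gaps. So they define a function on the regions of $DD'$, which proves injectivity. The last statement follows from Lemma \ref{adm}.
\end{proof}

Define $T$ to have one object, the words as $1$-cells, the diagrams as $2$-cells, and $\Map(Y_D,Y_{D'})$ as simplicial set of $3$-cells $D\to D'$. The compositions of $3$-cells in directions $1$, $2$ and $3$ are $\otimes$, $\times_P$ and composition of maps.

The associativity and interchange laws hold strictly. For direction $3$ this is the functoriality of $\otimes$ and $\times_P$. For directions $1$ and $2$, both sides of each law restrict a labelling to the pieces, apply the given maps, and glue. In particular each $T(w,w')$ is a simplicial category. We define $|T|$ as in Section \ref{weak}, starting from the realizations of the simplicial sets of $3$-cells.

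\begin{proposition}\label{real}
We have $|T|\simeq X$. Moreover $|T(w,w')|\simeq A(w,w')$ and $|T(*,*)|\simeq|\Lambda|$. Under these equivalences, composition in direction $2$ is composition of paths, and composition in direction $1$ is multiplication in $\Lambda$.
\end{proposition}

\begin{proof}
Consider the simplicial categories
\[
T_{p,q}=\Big(\coprod_{w_0,\dots,w_q}T(w_0,w_1)\times\dots\times T(w_{q-1},w_q)\Big)^p .
\]
Up to equivalence, $|T|$ is the realization of the bi-semi-simplicial space $BT_{p,q}$. Let $\tilde P=\coprod_wP^w$, and let $C_{p,q}=(\tilde P\times_\Lambda\dots\times_\Lambda\tilde P)^p$, with $q+1$ factors.

Define a simplicial functor $Y$ on $T_{1,q}$ by
\[
(D_1,\dots,D_q)\mapsto Y_{D_1}\times_P\dots\times_PY_{D_q},
\]
or by $w_0\mapsto P^{w_0}$ if $q=0$. Extend it to $T_{p,q}$ by taking products. Its values are contractible and map to $C_{p,q}$ by fibrations. Let $E_{p,q}$ be its homotopy colimit, given by the bar construction. Gluing of labellings makes $E$ a bi-semi-simplicial space, with maps
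\[
BT_{p,q}\longleftarrow E_{p,q}\longrightarrow C_{p,q}.
\]

The left map is a weak equivalence since the values of $Y$ are contractible. The homotopy fibre of the right map over a vertex $c$ is the homotopy colimit of the functor of fibres $Y_c$. By Lemma \ref{adm}(b) and the choice of generators, $Y_c$ is equivalent to a corepresentable functor. So this homotopy fibre is contractible.

Finally, $C_{p,\bullet}$ is the \v Cech nerve of the surjective fibration $\tilde P^p\to\Lambda^p$, so its realization is equivalent to $|\Lambda|^p$. The faces in $p$ are those of the nerve of $\Lambda$. All the assertions follow.
\end{proof}

\subsection{The weak units}

\begin{theorem}\label{final}
The following are equivalent.
\begin{itemize}
\item[(i)] Every $n$-type is the realization of a fair $n$-groupoid.
\item[(ii)] Every $n$-type is the realization of a semi-$n$-groupoid.
\item[(iii)] $n\le4$.
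\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{fair} and Theorem \ref{five}, it remains to show that (iii) implies (i). For $n\le2$, strict $n$-groupoids suffice \cite{MS}. Let $X$ be an $n$-type with $n=3$ or $4$. Taking coproducts, we may assume that $X$ is connected.

For words $w,w'$ with the same product $g$, define a simplicial category $T_*(w,w')$. Its objects are the pairs $(D,y)$, where $D:w\to w'$ and $y$ is a vertex of $Y_D$ over $(g,g)$. Its maps are the maps of $T(w,w')$ which preserve the chosen vertices. By Lemma \ref{adm}(a),(b) it is nonempty and all its mapping spaces are contractible. Since $\Gamma$ is a subgroup of $P$, the compositions in directions $1$ and $2$ lift to these categories, by gluing the chosen vertices. The lifts satisfy the same strict laws.

By Lemma \ref{adm}(b), each mapping space of $T(w,w')$ is empty or equivalent to a loop space of $A(w,w')$, that is, to $\Omega^3X$. It is thus an $(n-3)$-type. Apply to all mapping spaces of $T$ and $T_*$ the fundamental groupoid functor if $n=4$, and $\pi_0$ if $n=3$. These functors preserve products, and here they do not change homotopy types. Now $T(w,w')$ and $T_*(w,w')$ are strict $(n-2)$-categories with weakly invertible cells, hence fair $(n-2)$-groupoids. By Proposition \ref{real}, $T$ has become a semi-$n$-groupoid with $|T|\simeq X$.

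By Lemma \ref{fair}, we obtain two fair $(n-1)$-groupoids:
\begin{itemize}
\item $\mathbf A$ has all words as objects, hom-objects $T(w,w')$, and units $U(w)=T_*(w,w)$;
\item $\mathbf U$ has the words with product $1$ as objects, hom-objects $T_*(w,w')$, and the same units.
\end{itemize}
By Lemma \ref{loop}, $|\mathbf U|$ is contractible. Composition in direction $1$ makes $\mathbf A$ and $\mathbf U$ semigroups in fair $(n-1)$-groupoids. Forgetting the chosen vertices is a homomorphism $\mathbf U\to\mathbf A$. By Lemma \ref{fair} again, these data form a fair $n$-groupoid with one object, whose underlying semi-$n$-category is $T$.
\end{proof}

\section{Themes for further investigations}\label{further}

\textbf{a)} For $n=3,4$, Theorem \ref{final} realizes every $n$-type. We have not shown that realization is an equivalence of homotopy theories in these dimensions. Nor have we treated fair $3$- and $4$-categories which are not groupoids.

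\medskip
\textbf{b)} Proposition \ref{cycle} involves only cells of dimension at most $4$. It therefore applies to non-unital strict $\infty$-categories, with or without whiskering. We expect it to rule out the ``general'' conjecture of \cite{He} as well, but we have not compared $|-|$ with the homotopy theory constructed there. It does not conflict with the regular version, since $\alpha\otimes\varepsilon$ is not a regular composite.

\medskip
\textbf{c)} For $n\ge5$, it remains to characterize the $n$-types which fair $n$-groupoids do realize.

\end{document}
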